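# Crossed products by minimal homeomorphisms are approximately subhomogeneous

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be a minimal homeomorphism of an infinite compact metrizable space $X$. We prove that $C(X)\rtimes_\alpha\mathbb Z$ is an ASH algebra, with no assumption on the dimension of $X$ or on the mean dimension of $\alpha$. More precisely, it is an inductive limit of recursive subhomogeneous algebras whose dimension ratios are asymptotically at most the mean dimension. The ASH property was known in mean dimension zero, as a consequence of classification. Our proof is direct and applies to the non-classifiable crossed products. It also covers many non-simple ones, including all those of stable rank one that come from aperiodic homeomorphisms. An example shows that, without minimality, finiteness of all quotients is not sufficient.

**§0. Introduction**
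**§1. Notation and terminology**
**§2. Closing up the orbits**
**§3. Functions of small dimension growth**
**§4. The building blocks**
**§5. Proof of the main theorem**
**§6. An example**

## §0. Introduction

A $C^*$-algebra is subhomogeneous if the dimensions of its irreducible representations are bounded, and it is ASH if it is an inductive limit of subhomogeneous algebras. It is AH if the terms of the limit can be taken to be finite direct sums of corners of algebras $M_n(C(Y))$.

In the introduction to their classification of AH algebras with the ideal property, Gong, Jiang and Li [GJL] recall the conjecture that simple separable stably finite nuclear $C^*$-algebras are ASH. They also propose the study of AH and ASH decompositions of the crossed products $C(X)\rtimes_\alpha\mathbb Z$, simple or not. The recent paper [EHSSTW] lists the conjecture as open. It observes that, for examples coming from dynamics, the systematic way to obtain an ASH decomposition is through classification, and so requires $\mathcal Z$-stability.

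For a minimal homeomorphism, decompositions have been obtained in two ways.

1. *Direct constructions.* These were given by Putnam for the Cantor set [Pu1–2], by Elliott and Evans for irrational rotations [EE], and by Q. Lin and Phillips for diffeomorphisms (outlined in [LP]). Herstedt [H] extended Putnam's theorem to a class of non-minimal zero-dimensional systems.

2. *Classification.* This applies when $X$ is finite dimensional ([TW], [Lin]) and, by Elliott and Niu [EN], whenever $\alpha$ has mean dimension zero.

The second method cannot work in general, because Giol and Kerr [GK] found minimal homeomorphisms whose crossed products are not $\mathcal Z$-stable. For an arbitrary minimal homeomorphism it is known that the crossed product has stable rank one and that its orbit-breaking subalgebras are ASH (see [AL]). These subalgebras do not contain the unitary that implements $\alpha$.

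In this article we settle the question for all minimal homeomorphisms. We prove (Theorem 5.1) that

> *$C(X)\rtimes_\alpha\mathbb Z$ is the closure of an increasing union of unital recursive subhomogeneous algebras $B_n$, where the base space of matrix size $r$ in $B_n$ has dimension at most $(\operatorname{mdim}(\alpha)+2^{-n})\,r$.*

In particular the algebras of [GK] are ASH. In mean dimension zero the decomposition has slow dimension growth, so the $\mathcal Z$-stability theorem of [EN] follows again from [T] and [W].

The theorem is proved for every aperiodic homeomorphism that admits a continuous invariant choice of a point in each orbit closure. This includes every aperiodic homeomorphism whose crossed product has stable rank one (Corollary 5.6). Some condition of this kind is needed: §6 gives an aperiodic diffeomorphism of $\mathbb T^3$ whose crossed product is not ASH, although each of its quotients has a faithful trace. We make no claim about groups other than $\mathbb Z$, or about the general conjecture.

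The overall plan is Putnam's. One cuts the orbits on a small set and again on a much smaller set, closes up the resulting finite pieces, and compares the two unitaries so obtained by Berg's technique [B]. For this, the two unitaries must be joined by a path whose length is bounded independently of the cuts. On the Cantor set they lie in a finite dimensional algebra, so the bound is automatic. In general they lie in an algebra whose spectrum has large dimension compared with its matrix size, and the usual estimates of exponential length do not apply.

The new point is Lemma 2.3. If the pieces are closed up by a suitable explicit formula, then the sum of any two of the resulting unitaries is invertible, for reasons of positivity alone. They are therefore joined by a path of length less than $\pi$. The formula is a value of the Sz.-Nagy–Foias characteristic function [SF] of a weighted shift. It also gives explicit connecting maps, so that we obtain an inductive limit and not only a local approximation.

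The dimension estimate in §3 combines Lindenstrauss's method of approximating functions along orbit segments [L] with Voronoi tilings as in [GLT]. A local estimate of this type for orbit-breaking subalgebras is the main step of [EN].

## §1. Notation and terminology

**1.1.** Throughout, $X$ is a non-empty compact metrizable space, $\alpha$ is a homeomorphism of $X$, and $A=C(X)\rtimes_\alpha\mathbb Z$. The canonical unitary $u$ satisfies $u^*fu=f\circ\alpha$. For $x\in X$, let $\pi_x$ be the representation of $A$ on $\ell^2(\mathbb Z)$ given by
$$\pi_x(f)\delta_n=f(\alpha^nx)\delta_n,\qquad \pi_x(u)\delta_n=\delta_{n+1}.$$
The direct sum of the $\pi_x$ is faithful.

For an open set $V\subset X$, let $H(V)$ be the closure of $C_0(V)AC_0(V)$, and let $G(V)$ be the group of unitaries in $1+H(V)$. If $z\in G(V)$, then $\pi_x(z)-1$ is supported on the span of those $\delta_n$ with $\alpha^nx\in V$.

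**1.2.** In §§1–5 we assume the following.

> **(S)** The homeomorphism $\alpha$ has no periodic points, and there is a continuous map $t:X\to X$ such that $t\circ\alpha=t$ and $t(x)$ lies in the orbit closure of $x$ for every $x\in X$.

If $\alpha$ is minimal and $X$ is infinite, any constant map $t$ will do. More generally, (S) holds if $\alpha$ has a unique minimal set and this set is infinite. A reader interested only in the minimal case may assume that $t$ is constant.

Put $K=t(X)$. Since $t$ is constant on orbit closures, $t$ is the identity on $K$. Functions of the form $f\circ t$ are invariant, hence central in $A$.

**1.3.** Call a set $U$ **$N$-sparse** if $U,\alpha U,\dots,\alpha^NU$ are pairwise disjoint. We shall use two facts.

(a) *For each $N$, every sufficiently small neighbourhood of $K$ is $N$-sparse.* Indeed, if $x$ and $\alpha^jx$ both lie in $K$, then $\alpha^jx=t(\alpha^jx)=t(x)=x$, so $j=0$. Thus the compact sets $\alpha^jK$ are pairwise disjoint.

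(b) *For each neighbourhood $V$ of $K$ there is an $R$ such that any $R$ consecutive points of an orbit include a point of $V$.* Indeed, every orbit meets the interior of $V$, and $X$ is compact. We call $R$ a **return bound** for $V$.

**Definition 1.4.** For a continuous function $f$ on $X$, scalar or vector valued, put $f^{[j]}=f\circ\alpha^j\circ t$. We say that $f$ is **flat at $j$** if $f\circ\alpha^j=f^{[j]}$ on a neighbourhood of $K$. We say that $f$ is **flat** if it is flat at every $j\in\mathbb Z$.

When $K$ is a single point, a flat function is one that is constant near each point of the orbit of $K$.

**1.5.** A unital $C^*$-algebra $B$ is **recursive subhomogeneous** [Ph] if it is the last term of a finite sequence of pullbacks
$$B^{(0)}=0,\qquad B^{(r)}=B^{(r-1)}\oplus_{C(\Omega_r^0,M_r)}C(\Omega_r,M_r).$$
Here $\Omega_r^0$ is a closed subset of the compact space $\Omega_r$, and either may be empty. The pullback is taken over restriction and a unital homomorphism $B^{(r-1)}\to C(\Omega_r^0,M_r)$. We say that $B$ has **dimension ratio at most $c$** if it has such a decomposition in which the $\Omega_r$ are finite dimensional, metrizable, and satisfy $\dim\Omega_r\le cr$.

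**1.6.** Let $\mu\in[0,\infty]$ be the mean dimension of $\alpha$ [LW]. We need only the following immediate consequence of its definition. If $\mathcal U$ is a finite open cover and $\varepsilon>0$, then for some $L$ the cover $\bigvee_{j=0}^{L-1}\alpha^{-j}\mathcal U$ has a finite open refinement in which each point belongs to at most $(\mu+\varepsilon)L$ members. When $\mu=\infty$, all bounds involving $\mu$ are empty.

For $f:X\to\mathbb R^m$ we write
$$f^{(r)}(x)=\big(f(\alpha x),\dots,f(\alpha^rx)\big)\in\mathbb R^{mr}.$$
Euclidean spaces carry the maximum norm.

## §2. Closing up the orbits

**Definition 2.1.** A **cut function** is a continuous map $\gamma:X\to[0,1]$ that equals $1$ on a neighbourhood of $K$. We always write $\rho=(1-\gamma^2)^{1/2}$, and likewise $\rho'$ for $\gamma'$ and $\rho_n$ for $\gamma_n$.

The weighted shift $T=u\rho$ is nilpotent by 1.3(b), so $u-\rho=(1-T^*)u$ is invertible. Define
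$$s_\gamma=\rho-\gamma(u-\rho)^{-1}\gamma,\qquad v_\gamma=us_\gamma .$$

**Lemma 2.2.** *The element $s_\gamma$ is unitary, and $v_\gamma\in C^*(1,u\rho)$. If $\gamma$ vanishes off an open set $U$, then $s_\gamma\in G(U)$.*

*Proof.* Put $b=(u-\rho)^{-1}\gamma$. Then
$$ub=\rho b+\gamma,\qquad s_\gamma=\rho-\gamma b. \tag{1}$$
Hence
$$b^*b+s_\gamma^*s_\gamma=(\rho b+\gamma)^*(\rho b+\gamma)+(\rho-\gamma b)^*(\rho-\gamma b)=b^*b+1,$$
so $s_\gamma^*s_\gamma=1$. The same computation with $u^*$ in place of $u$ gives $s_\gamma s_\gamma^*=1$.

Since $u(u-\rho)^{-1}=(1-T^*)^{-1}$, we have
$$v_\gamma=T-(1-TT^*)^{1/2}(1-T^*)^{-1}(1-T^*T)^{1/2}\in C^*(1,T).$$
The last assertion holds because $\gamma$ and $\rho-1$ lie in $C_0(U)$. $\square$

The following lemma is the key to the paper.

**Lemma 2.3.** *For any two cut functions $\gamma$ and $\gamma'$, the element $s_\gamma+s_{\gamma'}$ is invertible.*

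*Proof.* It is equivalent to show that $v_\gamma+v_{\gamma'}$ is invertible. The set $Y=\{\gamma=\gamma'=1\}$ is a closed neighbourhood of $K$. Let $R$ be a return bound for it.

Fix $x\in X$, and let $p<q$ be consecutive integers $n$ with $\alpha^nx\in Y$. The space spanned by $\delta_{p+1},\dots,\delta_q$ reduces $\pi_x(u\rho)$ and $\pi_x(u\rho')$. By Lemma 2.2 it also reduces $\pi_x(v_\gamma+v_{\gamma'})$. We claim that this operator is injective on it.

Let $\xi$ be a vector in this space with $\pi_x(s_\gamma+s_{\gamma'})\xi=0$. In this proof, write $\gamma_n=\gamma(\alpha^nx)$, and similarly for $\rho,\gamma',\rho'$. Put $\eta=\pi_x(b)\xi$ with $b$ as in (1), and define $\eta'$ in the same way from $\gamma'$. Since $b=u^*\sum_{k\ge0}(\rho u^*)^k\gamma$, we have $\eta_n=\eta_n'=0$ for $n\ge q$. By (1), for every $n$,
$$\eta_{n-1}=\rho_n\eta_n+\gamma_n\xi_n,\qquad \eta'_{n-1}=\rho'_n\eta'_n+\gamma'_n\xi_n, \tag{2}$$
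$$(\rho_n+\rho_n')\,\xi_n=\gamma_n\eta_n+\gamma_n'\eta_n'. \tag{3}$$
In particular $\eta_{q-1}=\eta'_{q-1}=\xi_q$. For $p<n<q$ we have $\rho_n+\rho'_n>0$, so (2) and (3) determine $\xi$ from $\xi_q$ by downward induction. If $\xi\ne0$, we may therefore assume that $\xi_q=1$.

Suppose that $p<n<q$ and $\eta_n,\eta_n'>0$. By (3), $\xi_n\ge0$, and $\xi_n>0$ if $\gamma_n>0$ or $\gamma_n'>0$. Either $\rho_n>0$ or $\gamma_n=1$, so (2) gives $\eta_{n-1}>0$. Likewise $\eta'_{n-1}>0$.

By induction $\eta_p,\eta_p'>0$. But (3) at $n=p$ reads $0=\eta_p+\eta_p'$. This contradiction proves the claim.

It remains to bound the inverses uniformly. For $1\le r\le R$ and $x\in Y\cap\alpha^{-r}Y$, the restriction of $\pi_x(v_\gamma+v_{\gamma'})$ to the span of $\delta_1,\dots,\delta_r$ is a direct sum of blocks of the kind just considered, so it is invertible. It depends continuously on $x$, and $Y\cap\alpha^{-r}Y$ is compact. Hence the inverses of all blocks are uniformly bounded. So $v_\gamma+v_{\gamma'}$ is invertible in a faithful representation, and therefore in $A$. $\square$

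**Proposition 2.4.** *Let $P\subset C(X)$ be a finite set of flat functions and let $\delta>0$. Every sufficiently small open neighbourhood $U$ of $K$ has the following property. For any cut functions $\gamma,\gamma'$ vanishing off $U$, there is a unitary $w\in A$ such that*

1. *$w$ commutes with $P$;*
2. *$\|wuw^*-v_\gamma s_{\gamma'}^*\|<\delta$;*
3. *$\|w(ug)w^*-ug\|<\delta$ for every contraction $g\in P$ that vanishes on $U$.*

*Proof.* Choose $N>\pi/\delta$. Let $U$ be $N$-sparse and so small that $f\circ\alpha^j=f^{[j]}$ on $U$ for all $f\in P$ and $1\le j\le N$.

Put $y=s_\gamma s_{\gamma'}^*\in G(U)$. By Lemma 2.3, $y+1=(s_\gamma+s_{\gamma'})s_{\gamma'}^*$ is invertible. Thus $y=e^{ih}$ for a self-adjoint $h\in H(U)$ with $\|h\|<\pi$.

The elements $h_j=u^jhu^{-j}\in H(\alpha^jU)$, $0\le j\le N$, are mutually orthogonal. Define
$$w=\exp\Big(i\sum_{j=1}^N\frac{N+1-j}{N}\,h_j\Big).$$
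For $f\in P$ and $1\le j\le N$ we have $fh_j=f^{[j]}h_j=h_jf$. This proves the first assertion.

Since $u^*h_ju=h_{j-1}$,
$$u^*wuw^*=y\,\exp\Big(-\frac iN\sum_{j=1}^Nh_j\Big).$$
Hence $\|wuw^*-uy\|\le\pi/N<\delta$. As $uy=v_\gamma s_{\gamma'}^*$, this is the second assertion. The third follows because $w(ug)w^*=wuw^*g$ and $yg=g$. $\square$

## §3. Functions of small dimension growth

We need a dense algebra of flat functions. To control dimensions, we construct it so that its finite subsets have small dimension along orbit segments.

**Definition 3.1.** A **local rule of range $q$** is an operation on continuous maps $g:X\to\mathbb R^p$ of the form
$$\Phi(g)(x)=\Psi\big(c(t(x)),\,(g(\alpha^jx))_{|j|\le q}\big),$$
where $c$ is a continuous map from $K$ to a Euclidean space and $\Psi$ is a continuous map between Euclidean spaces.

Local rules are continuous for the uniform norm, and ranges add under composition. If $g$ is flat at all $|j|\le k+q$, then $\Phi(g)$ is flat at all $|j|\le k$.

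**Lemma 3.2.** *Let $f:X\to\mathbb R^m$ be continuous, let $\varepsilon>0$ and let $k\in\mathbb N$. There are a continuous map $g$ from $X$ to a Euclidean space and a local rule $\Phi$ with the following property. Whenever $g'$ is continuous and $\|g'-g\|\le1/4$, the function $f'=\Phi(g')$ satisfies:*

(a) *$\|f'-f\|\le\varepsilon$;*

(b) *$f'$ is flat at all $|j|\le k$;*

(c) *there is a constant $C$ such that $\dim f'^{(r)}(X)\le(\mu+\varepsilon)r+C$ for all $r$.*

*Proof.* We construct $g=(g_0,\dots,g_p)$ and the rule together. The formulas need only be continuous on the relevant compact set of values, since $\Psi$ can then be extended by Tietze's theorem.

*Step 1: windows.* By 1.6 there are an integer $L$ and a cover by non-empty open sets $O_1,\dots,O_p$ with two properties. Each point lies in at most $(\mu+\varepsilon/2)L$ of the sets, and $f\circ\alpha^l$ varies by less than $\varepsilon$ on each $O_i$ for $0\le l<L$.

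Choose $x_i\in O_i$ and continuous $g_i:X\to[0,1]$ vanishing off $O_i$, with $\max_{1\le i\le p}g_i=1$. Given $g'$, put
$$\kappa_i=\frac{(g_i'-\frac14)_+}{\sum_{i'=1}^p(g'_{i'}-\frac14)_+},\qquad F_l(x)=\sum_{i=1}^p\kappa_i(x)f(\alpha^lx_i)\quad(0\le l<L).$$
The $\kappa_i$ form a partition of unity, with $\kappa_i$ vanishing off $O_i$. Therefore $\|F_l-f\circ\alpha^l\|\le\varepsilon$. Moreover $(F_0,\dots,F_{L-1})$ takes its values in a finite union of linear subspaces of dimension at most $(\mu+\varepsilon/2)L$.

*Step 2: markers.* Choose $N>2k$ with $m(4L+2k+1)/N<\varepsilon/2$. Let $U$ be an $N$-sparse open neighbourhood of $K$ on which $\|f\circ\alpha^j-f^{[j]}\|<\varepsilon$ for $|j|\le k$. Let $g_0:X\to[0,1]$ be continuous, vanish off $U$, and equal $1$ on a neighbourhood $W$ of $K$. Let $R\ge k$ be a return bound for $W$.

The function $\varphi=\min\big(1,\,2(g_0'-\frac14)_+\big)$ vanishes off $U$ and equals $1$ on $W$. For $j\in\mathbb Z$ put
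$$a_j(x)=(R^2+1)\varphi(\alpha^jx)-j^2 .$$
Then $\max_ia_i(x)\ge1$. Let $\lambda_j(x)$ be proportional to $\big(a_j(x)-\max_ia_i(x)+1\big)_+$, normalized so that $\sum_j\lambda_j(x)=1$. If $\lambda_j(x)>0$, then $a_j(x)>0$, and so $\alpha^jx\in U$ and $|j|\le R$.

*Step 3: the rule.* Let $l(j)\in\{0,\dots,L-1\}$ be congruent to $-j$ modulo $L$. Define
$$f''(x)=\sum_j\lambda_j(x)F_{l(j)}(\alpha^{-l(j)}x),$$
$$f'(x)=f''(x)+\sum_{|j|\le k}\varphi(\alpha^{-j}x)\big(f^{[j]}(x)-f''(x)\big).$$
This is a local rule. At most one term of the last sum is non-zero at each point. Hence $f'(x)$ is a convex combination of vectors within $\varepsilon$ of $f(x)$, which proves (a). For $|j|\le k$ we have $f'=f^{[j]}$ on $\alpha^jW$, which proves (b).

*Step 4: the dimension count.* Fix $x$ and $r$. Call $i\in\mathbb Z$ **active** at $n$ if $\lambda_{i-n}(\alpha^nx)>0$. This means that the score
$$(R^2+1)\varphi(\alpha^ix)-(i-n)^2$$
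exceeds the largest score at $n$ minus $1$. If $i>i'$, the score of $i$ minus the score of $i'$ increases by at least $2$ when $n$ increases by $1$. So if $i$ is active at $n$, then no $i'<i$ is active at any later site.

Put $\nu=(r+2R)/N+1$. At most $\nu$ integers $i\in[1-R,r+R]$ satisfy $\alpha^ix\in U$, and these include all integers that are active somewhere in $[1,r]$. By the monotonicity just proved, at most $\nu$ sites in $[1,r]$ have more than one active integer. For each $i$, the sites at which $i$ is the only active integer form an interval $I_i$.

Call $[n_0,n_0+L)$ a **good window** if, for some $i$, it is contained in $I_i\cap[1,r]$, it satisfies $n_0\equiv i \pmod L$, and it has distance more than $k$ from $\{n:\alpha^nx\in U\}$. Good windows are pairwise disjoint, and on a good window
$$f'(\alpha^{n_0+l}x)=F_l(\alpha^{n_0}x)\qquad(0\le l<L).$$

The sites of $[1,r]$ outside the good windows are of three kinds:

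- at most $\nu$ have more than one active integer;
- at most $2L\nu$ lie in incomplete windows at the ends of the intervals $I_i\cap[1,r]$;
- at most $(2k+2L)\nu$ lie in windows too close to a visit to $U$.

There are finitely many possible positions for the good windows. By Step 1, $f'^{(r)}(X)$ is therefore contained in a finite union of linear subspaces of dimension at most
$$(\mu+\varepsilon/2)r+m(4L+2k+1)\nu .$$
By the choice of $N$, this proves (c). $\square$

**Proposition 3.3.** *There is a dense unital $*$-subalgebra $D\subset C(X)$, consisting of flat functions and closed under continuous functional calculus, with the following property. For every finite set $P\subset D$ and every $\varepsilon>0$, there are a tuple $e=(e_1,\dots,e_m)$ of real functions in $D$ and a constant $C$ such that $P\subset C^*(1,e)$ and*
$$\dim e^{(r)}(X)\le(\mu+\varepsilon)r+C\qquad\text{for all }r. \tag{4}$$

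*Proof.* Let $(h_n)$ be a dense sequence in $C(X,\mathbb R)$, and put $f_1=h_1$. Given $f_n$, apply Lemma 3.2 with a number $\varepsilon_n\le2^{-n-1}$ and with $k=n+q_1+\dots+q_{n-1}$. This gives a map $g_n$ and a rule $\Phi_n$, whose range we call $q_n$. Put $f_{n+1}=(g_n,h_{n+1})$.

Let $\mathcal B_n$ be the closed ball of radius $1/4$ about $g_n$. The first component of $\Phi_{n+1}$ is a continuous map $\Gamma_n:\mathcal B_{n+1}\to\mathcal B_n$, whose image lies within $\varepsilon_{n+1}$ of $g_n$. By continuity of the earlier maps, we can choose $\varepsilon_{n+1}$ so small that $\Gamma_j\cdots\Gamma_n(\mathcal B_{n+1})$ has diameter at most $1/n$ for all $j\le n$. For fixed $j$ these sets decrease with $n$. By completeness there are $\hat g_j\in\mathcal B_j$ with $\Gamma_j(\hat g_{j+1})=\hat g_j$ for all $j$.

Put $\hat f_n=\Phi_n(\hat g_n)$. Then $\hat g_n$ is the first component of $\hat f_{n+1}$. So for $j<n$, the function $\hat f_j$ is obtained from $\hat f_n$ by a local rule of range $q_j+\dots+q_{n-1}$. By 3.2(b) and the choice of $k$, $\hat f_j$ is flat at all $|i|\le n$. Since $n$ is arbitrary, $\hat f_j$ is flat.

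Let $D$ be the set of complex functions obtained from some $\hat f_n$ by a local rule. It is a unital $*$-algebra of flat functions, closed under continuous functional calculus. It is dense, because the last component of $\hat f_n$ is within $\varepsilon_n$ of $h_n$.

Given $P$ and $\varepsilon$, choose $n$ so large that $\varepsilon_n\le\varepsilon$ and every function in $P$ is obtained from $\hat f_n$ by a local rule. For suitable $c$ and $q$, all these functions are continuous functions of
$$e=\big(c\circ t,\ (\hat f_n\circ\alpha^j)_{|j|\le q}\big).$$
The function $c\circ t$ is constant along orbits, so $e^{(r)}(X)$ embeds in $c(K)\times\hat f_n^{(r+2q)}(X)$. Now (4) follows from 3.2(c). $\square$

We fix such an algebra $D$. By density and functional calculus, $D$ contains cut functions vanishing off any given open neighbourhood of $K$, and it contains every projection of $C(X)$.

## §4. The building blocks

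**4.1.** Let $e$ be a finite tuple of real functions in $D$, and let $\gamma\in D$ be a cut function. Let $R$ be a return bound for $\{\rho=0\}$. An open neighbourhood $V\subset\{\rho=0\}$ of $K$ is **admissible** for $(e,\gamma)$ if
$$e\circ\alpha^{-j}=e^{[-j]}\quad\text{and}\quad\rho\circ\alpha^{-j}=\rho^{[-j]}\qquad\text{on }V,\quad 0\le j\le R.$$
Admissible neighbourhoods exist because $e$ and $\rho$ are flat.

For admissible $V$, consider the $C^*$-algebra of all bounded functions from $G(V)$ to $A$. Let $E(e,\gamma,V)$ be the unital subalgebra generated by the constant functions $e_i$ and $u\rho$ and by the unitary $\mathbf z$ defined by $\mathbf z(z)=z$. For $z\in G(V)$, let $\operatorname{ev}_z:E(e,\gamma,V)\to A$ be evaluation at $z$.

**4.2.** For $1\le r\le R$, let $\Omega_r$ be the compact set of all
$$\omega=\big(e^{(r)}(x);\ \rho(\alpha x),\dots,\rho(\alpha^{r-1}x);\ \lambda\big),\qquad \rho(x)=\rho(\alpha^rx)=0,\quad\lambda\in\mathbb T.$$
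To $\omega$ we associate the following $r\times r$ matrices:

- the diagonal matrices $\operatorname{diag}\big(e_i(\alpha x),\dots,e_i(\alpha^rx)\big)$;
- the weighted shift with weights $\rho(\alpha x),\dots,\rho(\alpha^{r-1}x)$;
- the unitary $\operatorname{diag}(1,\dots,1,\lambda)$.

Let $M\subset\bigoplus_{r\le R}C(\Omega_r,M_r)$ be the unital $C^*$-algebra generated by these matrix functions. Let $\Omega_r^0\subset\Omega_r$ be the closed set on which some weight vanishes.

If $\omega\in\Omega_r^0$, then evaluation at $\omega$ is a direct sum of evaluations at points of smaller matrix size. If $\omega\notin\Omega_r^0$, then the range projections of the powers of the shift generate the diagonal. In that case evaluation at $\omega$ is irreducible, and $\omega$ can be recovered from its unitary equivalence class.

**Lemma 4.3.** *Every non-zero quotient $B$ of $E(e,\gamma,V)$ is recursive subhomogeneous, with base spaces that are closed subsets of the $\Omega_r$. If $\gamma$ is a projection, then $B$ is a finite direct sum of matrix algebras over commutative $C^*$-algebras.*

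*Proof.* We first show that $E(e,\gamma,V)$ is a quotient of $M$. Fix $x\in X$ and $z\in G(V)$. The integers $n$ with $\rho(\alpha^nx)=0$ divide $\mathbb Z$ into intervals $(p,q]$ of length at most $R$. The corresponding subspaces of $\ell^2(\mathbb Z)$, which we call blocks, reduce $\pi_x(e_i)$ and $\pi_x(u\rho)$.

Let $\Lambda=\{n:\alpha^nx\in V\}$. Each $n\in\Lambda$ is the right end of a block. By admissibility, for $n\in\Lambda$ and $0\le j\le R$,
$$e(\alpha^{n-j}x)=e(\alpha^{-j}t(x)),\qquad\rho(\alpha^{n-j}x)=\rho(\alpha^{-j}t(x)).$$
So all blocks ending in $\Lambda$ have the same length $l$ and carry the same matrices. Their sum is $\mathbb C^l\otimes\ell^2(\Lambda)$, on which $e_i$ and $u\rho$ act through $M_l\otimes1$.

On this space $z$ acts as $\operatorname{diag}(1,\dots,1,z_0)$ for a unitary $z_0$ on $\ell^2(\Lambda)$. On all other blocks $z$ acts as the identity. Apply the spectral theorem to $z_0$. It follows that the norm of any $*$-polynomial in $\pi_x(e_i),\pi_x(u\rho),\pi_x(z)$ is at most the norm of the same polynomial in $M$. Taking the supremum over $x$ and $z$ proves the assertion.

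Thus $B$ is a quotient of $M$. Replace each $\Omega_r$ and $\Omega_r^0$ by the closed subset of points at which evaluation factors through $B$. Every irreducible representation of $M$ is contained in a point evaluation, and hence by 4.2 is equivalent to one. So $B$ embeds in $\bigoplus_rC(\Omega_r,M_r)$. Let $B^{(r)}$ be its image in the first $r$ summands.

By 4.2, restriction of $B^{(r)}$ to $\Omega_r^0$ factors through $B^{(r-1)}$. The kernel $J$ of $B^{(r)}\to B^{(r-1)}$ is therefore contained in $C_0(\Omega_r\setminus\Omega_r^0,M_r)$.

Since $B^{(r-1)}$ has no irreducible representation of dimension $r$, evaluation at a point of $\Omega_r\setminus\Omega_r^0$ does not vanish on $J$. These evaluations are thus irreducible and mutually inequivalent on $J$. The Stone–Weierstrass theorem for liminal algebras [D, 11.1] gives $J=C_0(\Omega_r\setminus\Omega_r^0,M_r)$. Hence $B^{(r)}$ is the pullback described in 1.5.

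If $\gamma$ is a projection, all weights are $0$ or $1$. Then $\Omega_r^0$ is clopen, and each pullback is a direct sum. $\square$

**Lemma 4.4.** *Suppose that $e$ satisfies (4), and let $N\ge(|C|+3)/\varepsilon$. If $\gamma$ vanishes off an $N$-sparse set, then $\dim\Omega_r\le(\mu+2\varepsilon)r$ for all $r$.*

*Proof.* The set $\Omega_r$ is empty unless $r>N$. At most $r/N+1$ of the weights differ from $1$, so the weight vectors lie in a finite union of affine subspaces of dimension at most $r/N+1$. For $r>N$ we obtain
$$\dim\Omega_r\le(\mu+\varepsilon)r+C+(r/N+1)+1\le(\mu+2\varepsilon)r.\qquad\square$$

## §5. Proof of the main theorem

**Theorem 5.1.** *Let $\alpha$ be a homeomorphism of a compact metrizable space $X$ satisfying (S); for example, let $\alpha$ be minimal and $X$ infinite. Then there are unital subalgebras $B_1\subset B_2\subset\cdots$ of $C(X)\rtimes_\alpha\mathbb Z$ with dense union, such that $B_n$ is recursive subhomogeneous and has dimension ratio at most $\operatorname{mdim}(\alpha)+2^{-n}$. In particular, $C(X)\rtimes_\alpha\mathbb Z$ is an ASH algebra.*

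**5.2.** Let $a_1,a_2,\dots$ be dense in $A$. We construct the following objects by induction:

- an algebra $E_n=E(e_n,\gamma_n,V_n)$ for which $\dim\Omega_r\le(\mu+2^{-n})r$ (from now on $e_n$ denotes a tuple);
- a cut function $\gamma_n'\in D$ vanishing off $V_n$, and a unitary $w_n\in A$;
- a unital homomorphism $\phi_n:E_n\to E_{n+1}$;
- a finite set $\mathcal G_n\subset E_n$.

We put $z_n=s_{\gamma_n'}^*\in G(V_n)$ and define $\theta_n:E_n\to A$ by $\theta_n(b)=w_n^*\operatorname{ev}_{z_n}(b)w_n$. We require that

(i) $\|\theta_{n+1}\phi_n(b)-\theta_n(b)\|<2^{-n}$ for all $b\in\mathcal G_n$;

(ii) $a_1,\dots,a_n$ lie within $2^{1-n}$ of $\theta_{n+1}(\mathcal G_{n+1})$.

We also require that $\phi_n(\mathcal G_n)\subset\mathcal G_{n+1}$, and that $\mathcal G_n$ contain the images of the first $n$ terms of fixed dense sequences in $E_1,\dots,E_n$.

For $n=1$, take $w_1=1$ and choose $E_1$ by Proposition 3.3 and Lemma 4.4.

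**5.3.** Suppose that stage $n$ has been constructed. Choose a finite set $P\subset D$ that contains $\rho_n$, $\rho_n'$ and the components of $e_n$. Take $P$ so large that each $w_na_iw_n^*$, $i\le n$, is within $2^{-n}$ of a $*$-polynomial in $P$ and $u$, and fix these polynomials. Let $e_{n+1}$ be given by Proposition 3.3 for $P$ and $\varepsilon=2^{-n-2}$.

Let $\delta>0$ be small, as specified below in terms of the data chosen so far. Make the following choices in order.

1. Let $U$ be as in Proposition 2.4 for $P$ and $\delta$. Take it sparse enough for Lemma 4.4 to apply to $e_{n+1}$, and so small that
$$U\subset\{\gamma_n'=1\}\subset V_n\subset\{\gamma_n=1\}.$$
2. Let $\gamma_{n+1}\in D$ be a cut function vanishing off $U$.
3. Let $V_{n+1}$ be admissible for $(e_{n+1},\gamma_{n+1})$. Then $V_{n+1}\subset U$.
4. Let $\gamma_{n+1}'\in D$ be a cut function vanishing off $V_{n+1}$.
5. Let $w$ be given by Proposition 2.4 for $\gamma_{n+1}$ and $\gamma'_{n+1}$, and put $w_{n+1}=ww_n$.

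Thus $w$ commutes with $P$, it moves $u\rho_n$ and $u\rho_n'$ by less than $\delta$, and
$$\|wuw^*-v_{\gamma_{n+1}}z_{n+1}\|<\delta. \tag{5}$$

*The connecting map.* The constant functions in $E_{n+1}$ include $P$. They also include
$$u\rho_n=(u\rho_{n+1})\rho_n\qquad\text{and}\qquad u\rho_n'=(u\rho_{n+1})\rho_n'.$$
By Lemma 2.2 they include $v_{\gamma_n'}$ and $v_{\gamma_{n+1}}$. So
$$\tilde{\mathbf z}=v_{\gamma_n'}^*\,v_{\gamma_{n+1}}\,\mathbf z$$
is a unitary of $E_{n+1}$. Its value at $z\in G(V_{n+1})$ is $s_{\gamma_n'}^*s_{\gamma_{n+1}}z$, which lies in $G(V_n)$. Define
$$\phi_n(b)(z)=b\big(\tilde{\mathbf z}(z)\big)\qquad(b\in E_n,\ z\in G(V_{n+1})).$$
This homomorphism fixes the constant generators and sends $\mathbf z$ to $\tilde{\mathbf z}$. It therefore maps $E_n$ into $E_{n+1}$.

*Verification of (i).* We must compare the homomorphisms $\operatorname{ev}_{z_{n+1}}\circ\,\phi_n$ and $w\operatorname{ev}_{z_n}(\cdot)w^*$ on $\mathcal G_n$. They agree on $e_n$, and they differ by less than $\delta$ on $u\rho_n$. On $\mathbf z$ their values are
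$$v_{\gamma_n'}^*\,v_{\gamma_{n+1}}z_{n+1}\qquad\text{and}\qquad wz_nw^*=(wv_{\gamma_n'}^*w^*)(wuw^*).$$
By (5), these differ by at most $\delta+\|wv_{\gamma_n'}w^*-v_{\gamma_n'}\|$. The last term tends to zero with $\delta$, because $v_{\gamma'_n}$ is a fixed element of $C^*(1,u\rho_n')$. So the two homomorphisms are as close as we wish on the generators of $E_n$, and (i) holds when $\delta$ is small enough.

*Verification of (ii).* For $i\le n$, the element $w_{n+1}a_iw_{n+1}^*$ is within $2^{-n}$ of the chosen polynomial evaluated at $P$ and $wuw^*$. By (5), if $\delta$ is small enough, it is within $2^{1-n}$ of the same polynomial evaluated at $P$ and $v_{\gamma_{n+1}}z_{n+1}$. This last element lies in $\operatorname{ev}_{z_{n+1}}(E_{n+1})$. Choose $\mathcal G_{n+1}$ to contain preimages of these elements, together with the other elements required in 5.2. This completes the induction.

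**5.4.** By (i), the limits
$$\Theta_n=\lim_{m\to\infty}\theta_m\circ\phi_{m-1}\circ\dots\circ\phi_n$$
exist pointwise. They are unital homomorphisms $E_n\to A$, and $\Theta_{n+1}\phi_n=\Theta_n$. Hence the algebras $B_n=\Theta_n(E_n)$ increase.

On $\mathcal G_{n+1}$, the maps $\Theta_{n+1}$ and $\theta_{n+1}$ differ by at most $2^{-n}$. So (ii) shows that $\bigcup_nB_n$ is dense in $A$. By Lemmas 4.3 and 4.4, $B_n$ is recursive subhomogeneous with dimension ratio at most $\mu+2^{-n}$. This proves Theorem 5.1. $\square$

**Corollary 5.5.** *If (S) holds and $K$ has a basis of clopen neighbourhoods, then $A$ is an AH algebra, with the same bound on dimension ratios. This applies whenever $\alpha$ is minimal and some connected component of the infinite space $X$ is a single point.*

*Proof.* Choose each $\gamma_n$ to be the characteristic function of a clopen set, and use the last assertion of Lemma 4.3. In the minimal case, take $K$ to be a one-point component. $\square$

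The next corollary does not assume (S) in advance. The index argument in its proof is familiar from the zero-dimensional case (compare [Po]).

**Corollary 5.6.** *Let $\alpha$ be a homeomorphism without periodic points of a compact metrizable space $X$. If $C(X)\rtimes_\alpha\mathbb Z$ has stable rank one, then (S) holds. In particular, the crossed product is an ASH algebra.*

*Proof.* The boundary map in the Pimsner–Voiculescu sequence [PV], followed by the rank, assigns to each element of $K_1(A)$ an invariant continuous function $X\to\mathbb Z$. This assignment is compatible with restriction to closed invariant sets, and it sends $[u]$ to the constant $\pm1$.

Let $Y_1$ and $Y_2$ be distinct minimal sets. By stable rank one, some invertible element of $A$ has image close to $(u,1)$ in
$$(C(Y_1)\rtimes\mathbb Z)\oplus(C(Y_2)\rtimes\mathbb Z).$$
Its function equals $\pm1$ on $Y_1$ and $0$ on $Y_2$. So invariant clopen sets separate the minimal sets.

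Let $q:X\to Q$ be the quotient map onto the Stone space of the algebra of invariant clopen sets. The space $Q$ is compact, metrizable and zero-dimensional. Each fibre $q^{-1}(y)$ contains exactly one minimal set $Y_y$, and $Y_y$ lies in the orbit closure of every point of the fibre.

If an open set $O$ meets $Y_y$, then $\bigcup_j\alpha^jO$ contains $q^{-1}(y)$. It therefore contains all nearby fibres, so $O$ meets $Y_{y'}$ for $y'$ near $y$. Thus $y\mapsto Y_y$ is lower semicontinuous.

By Michael's theorem [M], a lower semicontinuous family of non-empty closed subsets of a complete metric space, indexed by a zero-dimensional compact space, has a continuous selection. If $\sigma:Q\to X$ is such a selection, then $t=\sigma\circ q$ satisfies (S). $\square$

## §6. An example

Every quotient of a unital ASH algebra is finite. We show that this necessary condition cannot replace (S).

Let $\beta\in\mathbb T$ have infinite order, and define $\alpha$ on $X=\mathbb T^3$ by
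$$\alpha(x_1,x_2,x_3)=(x_1x_2,\ x_2,\ \beta x_3).$$
There are no periodic points, so the quotients of $A$ are the crossed products of the closed invariant subsets. On each torus $\{x_2=\text{const}\}$ the map $\alpha$ is a translation, so every closed invariant set is a union of minimal sets. Consequently every non-zero quotient of $A$ has a faithful tracial state.

**Proposition 6.1.** *This crossed product is not an ASH algebra.*

*Proof.* We use the invariant of Exel and Loring [EL]. For unitaries $p,q$ with $\|p^*qpq^*-1\|<1$ and a bounded trace $\tau$, put
$$I_\tau(p,q)=\frac1{2\pi i}\,\tau\big(\log(p^*qpq^*)\big).$$
This number is constant along smooth paths of such pairs, as one sees by differentiating. For the usual trace $\operatorname{Tr}$ on matrices it is an integer, because a commutator has determinant $1$.

Let $a,\zeta\in C(X)$ be the first two coordinate functions. Then $\zeta$ is central and $u^*aua^*=\zeta$. Let $A_\theta$ be the quotient of $A$ corresponding to $x_2=e^{2\pi i\theta}$.

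Suppose that $A$ is ASH, and put $\varepsilon=1/100$. There is a separable unital subhomogeneous subalgebra $B$ containing unitaries $u',a'$ within $\varepsilon$ of $u,a$. Adjoining a central unitary preserves subhomogeneity, so we may assume that $\zeta\in B$. Let $B_\theta$ be the image of $B$ in $A_\theta$.

For small $\theta>0$ and a tracial state $\tau$ on $A_\theta$, we have
$$I_\tau(u',a')=I_\tau(u,a)=\theta\neq0.$$
The restriction of $\tau$ to $B_\theta$ lies in the closed convex hull of the normalized traces of irreducible representations. So $B_\theta$ has an irreducible representation in which $I_{\operatorname{Tr}}(u',a')$ is a non-zero integer.

These representations have bounded dimension. Let $\theta\to0$, pass to a pointwise convergent subsequence, and take a suitable irreducible summand of the limit. We obtain a finite dimensional irreducible representation $\sigma$ of $B$ with
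$$\sigma(\zeta)=1,\qquad I_{\operatorname{Tr}}\big(\sigma(u'),\sigma(a')\big)\ne0.$$

The kernel of $A\to A_0$ has an approximate unit consisting of functions of $\zeta$ that vanish at $1$. Hence $\sigma$ factors through $B_0$.

In $A_0$ the unitary $a$ is central. So the commutator of $\sigma(a')$ with any unitary matrix has norm at most $2\varepsilon$. Averaging over the unitary group shows that $\sigma(a')$ is within $2\varepsilon$ of a scalar, and hence within $4\varepsilon$ of a scalar of modulus one. Deforming $\sigma(a')$ to that scalar gives $I_{\operatorname{Tr}}(\sigma(u'),\sigma(a'))=0$, a contradiction. $\square$
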